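\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\res}{\mathrm{res}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Low-friction effective diffusion in multidimensional periodic potentials via truncated Fourier expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

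\begin{document}
\maketitle

\begin{abstract}
We study the effective diffusion coefficient $D_\gamma$ of Langevin dynamics in a periodic potential as the friction $\gamma$ tends to zero. In one dimension it is of order $1/\gamma$. For nonseparable potentials in higher dimensions, simulations have suggested a growth $\gamma^{-\sigma}$ with a potential-dependent exponent $\sigma<1$, and determining the exponent has been an open problem. We prove that $\sigma=1$ for every smooth potential in every dimension. For analytic potentials, $D_\gamma$ is within a power of $\log\log(1/\gamma)$ of $1/\gamma$. In two dimensions, $\gamma D_\gamma$ converges to a positive definite limit. The proofs construct observables that do not see the fast Hamiltonian motion. In the analytic case, these are mixtures of elementary observables, each obtained from a Fourier expansion truncated at an order dictated by the friction.
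\end{abstract}

\textbf{AMS subject classifications.} 35B27, 37J40, 60H10, 70H08, 82C31.

\textbf{Key words.} Effective diffusion, Fourier truncation, homogenization, invariant tori, Langevin dynamics, underdamped limit.

\section{Introduction}

A particle that moves in a periodic potential under friction and thermal noise is a basic model for an atom on a crystal surface. On large scales its position behaves like a Brownian motion, whose diffusion coefficient $D_\gamma$ is given by homogenization theory \cite{Rod89,HP04}. The dependence of $D_\gamma$ on the friction $\gamma$ is well understood for large $\gamma$, where the overdamped equation applies. For small $\gamma$, the particle follows the Hamiltonian flow for a long time before it feels the noise, and the fine structure of that flow matters.

In one dimension, Hairer and Pavliotis \cite{HP08} proved that $D_\gamma$ is of order $1/\gamma$ and identified the limit of $\gamma D_\gamma$. Their analysis uses the integrability of the flow, and it carries over to sums of one-dimensional potentials. For nonseparable potentials the flow is typically partly chaotic. Planar simulations by Chen, Baldan and Ying \cite{CBY96} indicated $D_\gamma\sim\gamma^{-\sigma}$ with $\sigma$ close to $1/2$, and Braun and Ferrando \cite{BF02} reported smaller exponents. Pavliotis, Stoltz and Vaes \cite{PSV23} developed a variance reduction method for this question. They found further evidence for an exponent $0<\sigma\le1$, and pointed out the lack of theoretical results. The upper bound $D_\gamma=O(1/\gamma)$ is elementary. To our knowledge, no lower bound that diverges as $\gamma\to0$ was available for a general nonseparable potential.

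We show that the exponent always equals one. In the plane, which is the setting of the simulations above, the law $D_\gamma\sim D_0/\gamma$ holds with $D_0>0$ for every smooth potential. In any dimension and for analytic potentials, it holds up to a power of an iterated logarithm. The smaller exponents seen numerically are therefore transient.

Our approach in the analytic case resembles that of Borodavka, Hirsch, Krumscheid and Zanoni \cite{BHKZ25}, who recover a homogenized density from multiscale data in two steps. First, they stop a Hermite series at an order tied to the small parameter. At that order a periodic oscillation leaves only an exponentially small trace, although the complete series would reproduce it. Second, they prove this for quadratic potentials and reach general ones by taking mixtures. We borrow the use of mixtures, and work with an observable instead of a density, in the trigonometric basis. A truncated expansion gives an almost conserved quadratic well around each periodic frequency, and a mixture of bumps built on these wells gives an almost conserved observable with a prescribed profile. The main difficulty is to keep the gradient of the mixture under control across resonances.

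No theorem of \cite{BHKZ25} is used, and several other ingredients are classical. We quote the KAM theorem from \cite{Kol54,Pos82}. Exponentially accurate averaging is due to Nekhoroshev \cite{Nek77} and Neishtadt \cite{Nei84}, and we follow the scheme of \cite{Pos93}. Confinement in wells around periodic frequencies is the idea of Lochak \cite{Loc92}. Applying such estimates near a KAM torus is the idea of Morbidelli and Giorgilli \cite{MG95}. These stability results concern deterministic orbits, and they do not provide the gradient bound that is needed in the presence of noise. Finally, first integrals are known to govern enhanced diffusion in periodic flows \cite{BGW89}, and approximate ones were used in \cite{DH15} to bound the conductivity of noisy oscillator chains from above.

\paragraph{Outline.} Section \ref{sec:setting} introduces the model and states the main theorem. Section \ref{sec:illustration} discusses a standard example and the size of the limit at low temperature. Section \ref{sec:analysis} contains the proof of the theorem, and Section \ref{sec:conclusion} lists the questions that remain.

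\section{Problem setting}\label{sec:setting}

Let $d\ge2$, $\T^d=(\R/2\pi\Z)^d$ and $V\in C^\infty(\T^d)$. For a friction $\gamma>0$ and an inverse temperature $\beta>0$, consider
\begin{equation}
\mathrm dq_t=p_t\dd t,\qquad \mathrm dp_t=-\nabla V(q_t)\dd t-\gamma p_t\dd t+\sqrt{2\gamma/\beta}\dd B_t,
\end{equation}
where $B$ is a standard Brownian motion in $\R^d$. With $H=|p|^2/2+V(q)$, the invariant probability measure on $\T^d\times\R^d$ is $\mu=Z_\beta^{-1}e^{-\beta H}\dd q\dd p$. We write $\ip\cdot\cdot$ and $\|\cdot\|$ for the inner product and the norm of $L^2(\mu)$. The generator is $\A+\gamma\mathcal S$, where
\[
\A=p\cdot\nabla_q-\nabla V\cdot\nabla_p,\qquad \mathcal S=\beta^{-1}\Delta_p-p\cdot\nabla_p .
\]

We use the following standard facts \cite{HP04,LS16,BFLS22}. For a unit vector $e$, the cell problem
\begin{equation}\label{eq:cell}
-(\A+\gamma\mathcal S)u_\gamma=e\cdot p
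\end{equation}
has a unique solution of mean zero in $L^2(\mu)$, and this solution is smooth. As $\varepsilon\to0$, the unwrapped position $\varepsilon\,e\cdot q_{t/\varepsilon^2}$ converges in law to a Brownian motion of variance $2D_\gamma(e)t$, where
\begin{equation}\label{eq:D}
D_\gamma(e)=\ip{u_\gamma}{e\cdot p}=\frac\gamma\beta\|\nabla_pu_\gamma\|^2 .
\end{equation}
Moreover, hypocoercivity \cite{BFLS22} gives a constant $C_0=C_0(V,\beta)$ such that
\begin{equation}\label{eq:hypo}
\|u_\gamma\|\le C_0/\gamma\qquad\text{for }0<\gamma\le1.
\end{equation}

\subsection{First integrals and the low-friction law}

An observable $\varphi$ that is conserved by the Hamiltonian flow changes only through friction and noise. If its gradient is moderate, it keeps its value for a time of order $1/\gamma$. If it is also correlated with the velocity, the particle travels ballistically during that time. This motivates the definitions
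\[
\I=\{\varphi\in L^2(\mu):\ \nabla_p\varphi\in L^2(\mu),\ \A\varphi=0\text{ as a distribution}\}
\]
and
\begin{equation}\label{eq:D0}
D_0(e)=\sup_{\varphi\in\I}\left\{2\ip\varphi{e\cdot p}-\beta^{-1}\|\nabla_p\varphi\|^2\right\}.
\end{equation}
Functions of $H$ belong to $\I$, but they are even in $p$ and contribute nothing. We will find further exact first integrals when $d=2$, and sufficiently accurate approximate ones in all dimensions. This leads to our main result, which is proved in Section \ref{sec:analysis}.

\begin{theorem}\label{thm:main}
Let $d\ge2$, $V\in C^\infty(\T^d)$ and $\beta>0$. For all $\gamma>0$ and all unit vectors $e$,
\begin{equation}\label{eq:sandwich}
\frac{D_0(e)}\gamma\le D_\gamma(e)\le\frac1{\beta\gamma},\qquad\text{and}\qquad\lim_{\gamma\to0}\gamma D_\gamma(e)=D_0(e).
\end{equation}
In addition, the following hold with constants $c,\gamma_0>0$ that do not depend on $\gamma$ or $e$.
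\begin{enumerate}[label=\roman*)]
\item If $V$ is real analytic, then for $\gamma\le\gamma_0$
\[
D_\gamma(e)\ge\frac c\gamma\left(\log\log\frac1\gamma\right)^{-(d+2)(d+4)}.
\]
\item For every smooth $V$ and every $\sigma<1$, we have $D_\gamma(e)\ge c\gamma^{-\sigma}$ for $\gamma\le\gamma_0$, where $c,\gamma_0$ may depend on $\sigma$. In particular,
\[
\lim_{\gamma\to0}\frac{\log D_\gamma(e)}{\log(1/\gamma)}=1.
\]
\item If $d=2$, then $D_0(e)\ge c$. Hence $c/\gamma\le D_\gamma(e)\le1/(\beta\gamma)$ for all $\gamma>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
There is no smallness assumption on $V$ or $\beta$. Our observables are supported at a large but fixed energy, where the potential is a small perturbation and the Gibbs weight does not depend on $\gamma$. For $d\ge3$, the theorem determines the exponent, but it does not decide whether $D_0(e)>0$.
\end{remark}

\section{Illustration}\label{sec:illustration}

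The numerical study \cite{PSV23} considers the potential
\[
V(q)=-\tfrac12(\cos q_1+\cos q_2)-\delta\cos q_1\cos q_2,
\]
which is separable for $\delta=0$. By Theorem \ref{thm:main} iii), $\gamma D_\gamma(e)$ has a positive limit for every coupling $\delta$ and every temperature. A slope $\sigma<1$ on a logarithmic plot can thus persist only over a bounded range of $\log\gamma$.

The limit may nevertheless be very small, which makes it hard to observe. Let $E_*(e)$ be the infimum of the energies $E$ for which some $\varphi\in\I$ supported in $\{H\le E\}$ satisfies $\int\varphi\,e\cdot p\dd q\dd p\ne0$. This number does not depend on $\beta$, and it plays the role of the barrier in an Arrhenius law.

\begin{corollary}
If $d=2$, then $E_*(e)<\infty$ and $\lim_{\beta\to\infty}\beta^{-1}\log D_0(e)=-(E_*(e)-\min V)$.
\end{corollary}

\begin{proof}
If $\varphi\in\I$ and $\zeta\in C_c^\infty(\R)$, then $\varphi\,\zeta(H)e^{-\beta H}\in\I$. Hence $D_0(e)>0$ implies $E_*<\infty$.

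Let $E>E_*$, and take $\varphi$ as in the definition of $E_*$. Inserting the best multiple of $\varphi e^{\beta H}$ in \eqref{eq:D0} gives $D_0(e)\ge ce^{-\beta E}/(\beta Z_\beta)$ for $\beta\ge1$. Since $\beta^{-1}\log Z_\beta\to-\min V$, the lower bound follows.

Let $E<E_*$, and let $0\le\zeta\le1$ be smooth, equal to one on $(-\infty,E]$, and supported below $E_*$. Every $\varphi\in\I$ is orthogonal to $\zeta(H)\,e\cdot p$. As $(1-\zeta(H))\,e\cdot p$ is odd in $p$, the Gaussian Poincar\'e inequality in $p$ yields
\[
|\ip\varphi{e\cdot p}|\le\beta^{-1/2}\|\nabla_p\varphi\|\,\|p\mathbf 1_{H>E}\|.
\]
Therefore $D_0(e)\le\|p\mathbf 1_{H>E}\|^2\le e^{-\beta(E-\min V)+o(\beta)}$.
\end{proof}

\section{Asymptotic analysis}\label{sec:analysis}

We first reduce lower bounds on $D_\gamma$ to the construction of suitable observables, and we recall the invariant tori near which they live. We then treat analytic, smooth and planar potentials in turn. The letters $c,C$ denote positive constants that may change from line to line and never depend on $\gamma$. For $k\in\Z^d$ we write $|k|=\sum_i|k_i|$, and $B(r)$ is the open ball of radius $r$ about the origin of $\R^d$.

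\subsection{From observables to diffusion bounds}

\begin{lemma}\label{lem:test}
If $\varphi$ is Lipschitz with compact support, or if $\varphi\in\I$, then
\begin{equation}\label{eq:test}
\ip\varphi{e\cdot p}=\ip{\A\varphi}{u_\gamma}+\frac\gamma\beta\ip{\nabla_p\varphi}{\nabla_pu_\gamma}.
\end{equation}
Consequently, if $\gamma\le1$ and $2C_0\|\A\varphi\|<\gamma\ip\varphi{e\cdot p}$, then
\begin{equation}\label{eq:lower}
\gamma D_\gamma(e)\ge\frac{\beta\ip\varphi{e\cdot p}^2}{4\|\nabla_p\varphi\|^2}.
\end{equation}
\end{lemma}

\begin{proof}
For compactly supported $\varphi$, multiply \eqref{eq:cell} by $\varphi$ and integrate by parts, using that $\A$ is antisymmetric in $L^2(\mu)$. For general $\varphi\in\I$, apply this to $\varphi\,\zeta(H/R)\in\I$, where $\zeta\in C_c^\infty(\R)$ equals one near zero. Then let $R\to\infty$, noting that $|\nabla_p\zeta(H/R)|\le CR^{-1/2}$. By \eqref{eq:D} and \eqref{eq:hypo}, the right-hand side of \eqref{eq:test} is at most
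\[
C_0\gamma^{-1}\|\A\varphi\|+\big(\gamma D_\gamma(e)/\beta\big)^{1/2}\|\nabla_p\varphi\|,
\]
and \eqref{eq:lower} follows.
\end{proof}

\begin{proposition}\label{pro:limit}
The statements in \eqref{eq:sandwich} hold.
\end{proposition}

\begin{proof}
Put $v_\gamma=\gamma u_\gamma$, so that $\gamma D_\gamma(e)=\ip{v_\gamma}{e\cdot p}=\beta^{-1}\|\nabla_pv_\gamma\|^2$. Gaussian integration by parts gives $\ip{v_\gamma}{e\cdot p}\le\beta^{-1}\|\nabla_pv_\gamma\|$. Thus $\|\nabla_pv_\gamma\|\le1$, which is the upper bound. For $\varphi\in\I$, equation \eqref{eq:test} reads
\begin{equation}\label{eq:riesz}
\ip\varphi{e\cdot p}=\beta^{-1}\ip{\nabla_p\varphi}{\nabla_pv_\gamma}.
\end{equation}
Completing the square in \eqref{eq:D0} shows that $D_0(e)\le\gamma D_\gamma(e)$.

By \eqref{eq:hypo}, every sequence $\gamma\to0$ has a subsequence along which $v_\gamma\rightharpoonup v$ and $\nabla_pv_\gamma\rightharpoonup\nabla_pv$ in $L^2(\mu)$. Since $\A v_\gamma=-\gamma(e\cdot p+\mathcal Sv_\gamma)\to0$ in the sense of distributions, we have $v\in\I$. Taking $\varphi=v$ in \eqref{eq:riesz} and passing to the limit gives $\ip v{e\cdot p}=\beta^{-1}\|\nabla_pv\|^2$. Along the subsequence, therefore,
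\[
\gamma D_\gamma(e)\to\ip v{e\cdot p}=2\ip v{e\cdot p}-\beta^{-1}\|\nabla_pv\|^2\le D_0(e).\qedhere
\]
\end{proof}

\subsection{Invariant tori at high energy}

Fix a unit vector $e$. Let $\Omega=\{\omega\in\R^d:|\omega-e|<1/4\}$ and
\[
\Omega_\alpha=\{\omega\in\Omega:\ \operatorname{dist}(\omega,\partial\Omega)\ge\alpha,\ |k\cdot\omega|\ge\alpha|k|^{-d}\text{ for all }k\in\Z^d\setminus\{0\}\}.
\]
The substitution $p=\lambda p'$ turns $H$ into $\lambda^2(|p'|^2/2+\lambda^{-2}V)$, which is nearly integrable for large $\lambda$. In the original variables, the KAM theorem takes the following form.

\begin{theorem}[P\"oschel \cite{Pos82}, Kolmogorov \cite{Kol54,BGGS84}]\label{thm:kam}
Let $\alpha>0$ be small and $\omega_0\in\Omega_\alpha$. For all sufficiently large $\lambda$, the following hold.
\begin{enumerate}[label=\alph*)]
\item There are an open set $U\subset\T^d\times\R^d$ and a $C^\infty$ diffeomorphism $(\Theta,W)\colon U\to\T^d\times\Omega$ such that $|W-p/\lambda|\le1/50$, and the torus $W^{-1}(\omega)$ is invariant under the Hamiltonian flow for every $\omega\in\Omega_\alpha$.
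\item If $V$ is real analytic, there are $r_0>0$ and a real analytic symplectic embedding $\Psi_0$ of $\T^d\times B(r_0)$ into $\{|p/\lambda-e|<1/2\}$ such that
\[
H\circ\Psi_0(\theta,I)=E+\lambda\omega_0\cdot I+\tfrac12I\cdot\Gamma(\theta)I,
\]
where $E$ is a constant and the matrix $\Gamma(\theta)$ is real analytic and positive definite.
\end{enumerate}
\end{theorem}

We fix $\alpha\le1/20$ so small that $\Omega_\alpha$ has positive measure. When $d=2$, we also require that the compact set of angles
\begin{equation}\label{eq:cantor}
\mathcal C=\{\vartheta:\ |\vartheta-\arg e|\le1/20,\ |k\cdot(\cos\vartheta,\sin\vartheta)|\ge2\alpha|k|^{-2}\text{ for all }k\ne0\}
\end{equation}
have positive measure. Both are possible because each $k$ removes a set of measure $O(\alpha|k|^{-d-1})$. We then fix $\omega_0$ and $\lambda$, with $\lambda^2\ge100\max|V|$.

All observables below are nonnegative and supported in $\{|p/\lambda-e|\le1/2\}$. On this set $\mu$ is comparable to Lebesgue measure, and $e'\cdot p\ge\lambda/4$ for all unit vectors $e'$ with $|e'-e|\le1/4$. Hence
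\begin{equation}\label{eq:corr}
\ip\varphi{e'\cdot p}\ge c\int\varphi\dd q\dd p\qquad\text{for all such }e'.
\end{equation}

\subsection{Analytic potentials}

The construction has three steps. We prove an averaging lemma with a Fourier cutoff, apply it to a single quadratic well, and then combine many wells. The Poisson bracket is $\{f,g\}=\partial_\theta f\cdot\partial_Ig-\partial_If\cdot\partial_\theta g$, so that $\A\varphi=\{\varphi,H\}$ in any symplectic coordinates.

\subsubsection{Averaging with a Fourier cutoff}

Fix $s>0$. Given $0<r\le1$ and $0<t\le1$, let $\D_t$ be the complex domain $\{|\operatorname{Im}\theta|_\infty<ts,\ |I|<tr\}$. For $f=\sum_kf_k(I)e^{ik\cdot\theta}$, put
\[
\|f\|_t=\sum_{k\in\Z^d}e^{ts|k|}\sup_{|I|<tr}|f_k(I)|.
\]
This norm is submultiplicative and dominates the supremum over $\D_t$. Cauchy's estimates give $\|\partial_\theta f\|_{t-\delta}+r\|\partial_If\|_{t-\delta}\le C\|f\|_t/\delta$. It follows that the $j$-fold bracket of $g$ with $\chi$ has norm at most $(Cj\|\chi\|_t/(r\delta^2))^j\|g\|_t$ at level $t-\delta$. Summing the Lie series, we see that if $\|\chi\|_t\le cr\delta^2$, then the Hamiltonian flow $\Phi^\tau$ of $\chi$ maps $\D_{t-\delta}$ into $\D_t$ for $0\le\tau\le1$, with
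\begin{equation}\label{eq:lie}
|\Phi^\tau-\id|\le\frac{C\|\chi\|_t}{r\delta},\qquad\|g\circ\Phi^\tau-g\|_{t-\delta}\le\frac{C\|\chi\|_t\|g\|_t}{r\delta^2}.
\end{equation}

Given a frequency $\omega\in\R^d$ and a cutoff $K$, we split $f=f^\res+f^\osc+f^>$. The three parts contain, respectively, the modes with $|k|\le K$ and $k\cdot\omega=0$, those with $|k|\le K$ and $k\cdot\omega\ne0$, and those with $|k|>K$. The next lemma is a crude version of the normal form lemma of \cite{Pos93}, and we include its proof.

\begin{lemma}\label{lem:avg}
There are $c,C,K_0>0$, depending only on $d$ and $s$, with the following property. Let $K\ge K_0$ and $\nu>0$, and assume that $|k\cdot\omega|\ge\nu$ whenever $|k|\le K$ and $k\cdot\omega\ne0$. Let $\mathcal H=\omega\cdot I+h_0(I)+f(\theta,I)$ be real analytic, with
\[
\|f\|_1\le\varepsilon,\qquad\|h_0\|_1+\varepsilon\le m,\qquad\kappa:=\frac{mK^2}{\nu r}\le c .
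\]
Then there is an injective real analytic symplectic map $\Psi\colon\D_{1/2}\to\D_1$ such that
\[
\mathcal H\circ\Psi=\omega\cdot I+h_0+Z+R,\qquad Z=Z^\res,
\]
and
\[
|\Psi-\id|\le\frac{C\varepsilon K}{\nu r},\qquad\|Z-f^\res\|_{1/2}\le C\kappa\varepsilon,\qquad\|R\|_{1/2}\le C\varepsilon e^{-cK}.
\]
\end{lemma}

\begin{proof}
Let $\delta=(\log4)/(sK)$, $t_j=1-j\delta$ and $J=\lfloor1/(2\delta)\rfloor\ge1$. Start from $Z_0=0$ and $R_0=f$. Suppose that after $j<J$ steps the Hamiltonian is $\omega\cdot I+h_0+Z_j+R_j$, where $Z_j=\sum_{i<j}R_i^\res$ and $\|R_i\|_{t_i}\le2^{-i}\varepsilon$ for $i\le j$.

Solve $\omega\cdot\partial_\theta\chi=R_j^\osc$ mode by mode. Then $\|\chi\|_{t_j}\le2^{-j}\varepsilon/\nu\le C\kappa r\delta^2$, so \eqref{eq:lie} applies to the flow $\Phi^\tau$ of $\chi$. Put $Y=h_0+Z_j+R_j$, whose norm at level $t_j$ is at most $3m$. Since $\{\omega\cdot I,\chi\}=-R_j^\osc$, composing with $\Phi^1$ gives the Hamiltonian $\omega\cdot I+h_0+Z_{j+1}+R_{j+1}$, with
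\[
R_{j+1}=R_j^>+S_j,\qquad S_j=Y\circ\Phi^1-Y-\int_0^1\big(R_j^\osc\circ\Phi^\tau-R_j^\osc\big)\dd\tau .
\]
We have $\|R_j^>\|_{t_{j+1}}\le e^{-s\delta K}\|R_j\|_{t_j}\le2^{-j}\varepsilon/4$, and $\|S_j\|_{t_{j+1}}\le C\kappa2^{-j}\varepsilon$ by \eqref{eq:lie}. For small $\kappa$, this closes the induction.

Let $\Psi$ be the composition of the $J$ maps, $Z=Z_J$ and $R=R_J$. The bound on $R$ follows from $2^{-J}\le Ce^{-cK}$, the bound on $Z$ from $R_{j+1}^\res=S_j^\res$, and the bound on $\Psi$ from summing the displacements in \eqref{eq:lie}.
\end{proof}

\subsubsection{A quadratic well at a periodic frequency}

Let $N$ be a large integer, which will be the cutoff, and set
\begin{equation}\label{eq:param}
\eta=N^{-3},\quad M=N^{3d},\quad n=N^{3d+1},\quad T_*=n^{4d+4},\quad\ell=\frac\eta{T_*},\quad\Delta=\frac{n^{d+1}}{T_*}.
\end{equation}
Call $\omega\in\R^d$ \emph{good} if $\operatorname{dist}(k\cdot\omega,\Z)\ge\Delta$ for all $k\in\Z^d$ with $0<|k|_\infty\le n$. The next lemma says that every frequency is close to a periodic one, and that for good frequencies the period is prescribed up to a factor of two.

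\begin{lemma}\label{lem:dioph}
For large $N$ and every $\omega\in\R^d$, there are an integer $T\in[T_*/M,2T_*]$ and $\omega'\in T^{-1}\Z^d$ with $|\omega-\omega'|_\infty\le\eta/T$. If $\omega$ is good, one can take $T\ge T_*$.
\end{lemma}

\begin{proof}
Divide $\R^d/\Z^d$ into $M$ cubes of side $\eta$. Two of the points $j(T_*/M)\omega$, $0\le j\le M$, lie in the same cube, which gives the first claim.

If $\omega$ is good, then $|\sum_{T_*<T\le2T_*}e^{2\pi iTk\cdot\omega}|\le1/(2\Delta)$ for $0<|k|_\infty\le n$. By the Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT97}, the points $T\omega$ with $T_*<T\le2T_*$ have discrepancy modulo one at most
\[
C\left(\frac1n+\frac{n^d}{T_*\Delta}\right)=\frac{2C}n<\eta^d .
\]
Hence one of them lies in $[0,\eta)^d$ modulo one.
\end{proof}

\begin{assumption}\label{as:near}
The Hamiltonian $\mathcal H=h(I)+f(\theta,I)$ is real analytic on $\D_1$ with $r=4\rho$, where $1/N\le\rho\le1/4$. For some $b\ge1$:
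\begin{enumerate}[label=\roman*)]
\item $|\nabla h|\le b$ and $|\nabla^2h|\le b$ on the complex ball of radius $4\rho$;
\item $\nabla^2h\ge b^{-1}\mathrm{Id}$ on the real ball $B(4\rho)$;
\item $\|f\|_1\le\ell^6$.
\end{enumerate}
\end{assumption}

In the next two results, the constants and the threshold for $N$ depend only on $d,s,b$. For $y\in B(2\rho)$, choose $T$ and $\omega'$ by Lemma \ref{lem:dioph} with $\omega=\nabla h(y)$, and put $r_y=\eta/T$. Call $y$ good if $\nabla h(y)$ is good. Then
\begin{equation}\label{eq:radii}
\ell/2\le r_y\le M\ell\quad\text{for all }y,\qquad r_y\le\ell\quad\text{for good }y.
\end{equation}
Note that $M\ell/\rho\to0$ as $N\to\infty$.

\begin{lemma}\label{lem:well}
Under Assumption \ref{as:near} and for large $N$, for each $y\in B(2\rho)$ there is a smooth function $G_y\colon\T^d\times B(4\rho)\to[0,1]$ that equals one if $|I-y|\le\sqrt d\,\ell$, vanishes if $|I-y|\ge Cr_y$, and satisfies
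\[
|\nabla G_y|\le C/\ell,\qquad|\{G_y,\mathcal H\}|\le C\ell^{-2}e^{-cN}.
\]
\end{lemma}

\begin{proof}
By strong convexity, there is a real point $z$ with $\nabla h(z)=\omega'$ and $|z-y|\le Cr_y$. We translate the actions so that $z=0$. The function $h_0(I)=h(I)-h(0)-\omega'\cdot I$ satisfies $|h_0(I)|\le C|I|^2$ for complex $I$, and
\[
|I|^2/(2b)\le h_0(I)\le b|I|^2/2\qquad\text{for real }I.
\]
By \eqref{eq:radii}, there is $C_1$ such that $|I-y|\le\sqrt d\,\ell$ implies $|I|\le C_1r_y$. Put $C_2=bC_1^2/2+1$ and $r=16\sqrt{2b(2C_2+1)}\,r_y$.

Since $k\cdot\omega'\in T^{-1}\Z$, we can apply Lemma \ref{lem:avg} to $\mathcal H-h(0)$ with radius $r$ and
\[
K=N,\qquad\nu=1/T,\qquad\varepsilon=\ell^6,\qquad m=Cr_y^2 .
\]
Indeed, $\kappa\le Cr_yTN^2=C/N$. As $NT\le1/\ell$, the resulting map satisfies $|\Psi-\id|\le C\ell^4$. By Cauchy's estimates, $\Psi-\id=O(\ell^3)$ in $C^1$ on $\T^d\times B(r/4)$. The image of this set therefore contains $\T^d\times B(r/8)$, and there we define
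\[
Q=(h_0+Z+R)\circ\Psi^{-1}.
\]
Then $Q-h_0=O(\ell^3)$ in $C^1$, so that $|Q-h_0|\le r_y^2$ and $|\nabla Q|\le Cr_y$.

We have $Q\circ\Psi=\mathcal H\circ\Psi-h(0)-\omega'\cdot I$, and $\omega'\cdot I$ Poisson-commutes with $h_0$ and $Z$. Consequently,
\[
\{Q,\mathcal H\}\circ\Psi=\omega'\cdot\partial_\theta R=O(e^{-cN}).
\]
Let $\zeta\colon\R\to[0,1]$ be smooth, equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$. Set $G_y=\zeta(Q/(C_2r_y^2))$. This function equals one for $|I|\le C_1r_y$. It vanishes for $|I|\ge r/16$, so it extends smoothly by zero. The two bounds follow from the chain rule and \eqref{eq:radii}.
\end{proof}

\subsubsection{Extension to a general profile}

A single bump has width at most $M\ell$, a negative power of $N$, and its gradient is correspondingly large. A normalized mixture of bumps varies only on the scale $\rho$, except on a set of very small measure.

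\begin{proposition}\label{pro:mixture}
Under Assumption \ref{as:near} and for large $N$, there is a smooth $\varphi\ge0$ with compact support in $\T^d\times B(2\rho)$ such that
\[
\int\varphi\dd\theta\dd I\ge c\rho^d,\qquad\int|\nabla\varphi|^2\dd\theta\dd I\le C\rho^{d-2},\qquad|\{\varphi,\mathcal H\}|\le e^{-cN}.
\]
\end{proposition}

\begin{proof}
Let $\psi(I)=\max\{1-|I|/\rho,0\}$. With sums over the grid points $y\in\ell\Z^d\cap B(2\rho)$, define
\[
\varphi=\frac{\sum_y\psi(y)G_y}{\sum_yG_y}\qquad\text{for }|I|<3\rho/2 .
\]
By Lemma \ref{lem:well}, the denominator is at least one. At a given point $(\theta,I)$, only grid points with $|I-y|\le CM\ell$ contribute, and there are at most $CM^d$ of them. Thus $|\varphi-\psi|\le CM\ell/\rho\le1/4$, which gives the first bound. Also, $\varphi=0$ for $|I|\ge5\rho/4$, so $\varphi$ extends smoothly by zero. The quotient rule gives
\begin{equation}\label{eq:quotient}
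\nabla\varphi=\frac{\sum_y(\psi(y)-\varphi)\nabla G_y}{\sum_yG_y},
\end{equation}
and the same formula holds for the bracket with $\mathcal H$. Hence $|\{\varphi,\mathcal H\}|\le CM^d\ell^{-2}e^{-cN}$, which is the third bound after decreasing $c$.

Let $\mathcal B$ be the set of $I$ within distance $CM\ell$ of a grid point that is not good. For $I\notin\mathcal B$, only good grid points contribute. By \eqref{eq:radii} they lie within $C\ell$ of $I$, so their number is bounded and each satisfies $|\psi(y)-\varphi|\le C\ell/\rho$. From \eqref{eq:quotient} we obtain
\[
|\nabla\varphi|\le C/\rho\quad\text{if }I\notin\mathcal B,\qquad|\nabla\varphi|\le CM^{d+1}/\rho\quad\text{if }I\in\mathcal B .
\]
If $I\in\mathcal B$, then $\operatorname{dist}(k\cdot\nabla h(I),\Z)\le\Delta+CnM\ell\le C\Delta$ for some $0<|k|_\infty\le n$. For each such $k$, this condition defines a set of frequencies of measure at most $C\Delta$ in every unit cube. Since $\nabla h$ is bounded and bi-Lipschitz, $|\mathcal B|\le Cn^d\Delta=Cn^{2d+1}/T_*$. Using $M\le n$ and $\rho^d\ge1/n$, we conclude that
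\[
\int_{\T^d\times\mathcal B}|\nabla\varphi|^2\le\frac{Cn^{4d+3}}{T_*\rho^2}=\frac C{n\rho^2}\le C\rho^{d-2}.
\]
The rest of the support contributes at most $C\rho^{d-2}$ as well.
\end{proof}

\begin{remark}
The cutoff $N$ is constrained from both sides. It must be at least a multiple of $\log(1/\gamma)$ for Lemma \ref{lem:test} to apply. By Assumption \ref{as:near} iii), it cannot exceed a negative power of $\|f\|_1$. Raising the energy would make $f$ smaller, but at a prohibitive cost in the Gibbs weight. We instead keep the energy fixed and move closer to an invariant torus.
\end{remark}

\begin{proposition}\label{pro:analytic}
If $V$ is real analytic, then $\gamma D_\gamma(e')\ge c(\log\log(1/\gamma))^{-(d+2)(d+4)}$ for all small $\gamma$ and all unit vectors $e'$ with $|e'-e|\le1/4$.
\end{proposition}

\begin{proof}
Let $N=\lceil C_3\log(1/\gamma)\rceil$, $K=\lceil C_4\log N\rceil$ and $r=c_1K^{-(d+2)}$, with constants to be chosen. Take $s>0$ so small that $\Gamma$ in Theorem \ref{thm:kam} b) is analytic in a strip of width $2s$. Apply Lemma \ref{lem:avg} to $H\circ\Psi_0-E$ with
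\[
\omega=\lambda\omega_0,\quad h_0=0,\quad f=\tfrac12I\cdot\Gamma(\theta)I,\quad\nu=\lambda\alpha K^{-d},\quad\varepsilon=m=Cr^2 .
\]
Here $\kappa\le Cc_1$, and the only resonant mode is $k=0$. For small $c_1$ we obtain
\[
H\circ\Psi_0\circ\Psi=h(I)+R,\qquad h(I)=E+\lambda\omega_0\cdot I+Z(I),\qquad\|R\|_{1/2}\le Ce^{-cK}.
\]
Moreover, $\|Z-\frac12I\cdot\bar\Gamma I\|_{1/2}\le Cc_1r^2$, where the mean $\bar\Gamma$ of $\Gamma$ is positive definite. By Cauchy's estimates, $\nabla^2h=\bar\Gamma+O(c_1)$ for $|I|<r/4$.

Fix $c_1$ small and set $\rho=r/16$. Then parts i) and ii) of Assumption \ref{as:near} hold with $b$ independent of $\gamma$. Since $\ell$ is a fixed negative power of $N$, part iii) holds in the strip of width $s/2$ once $C_4$ is large. Also, $\rho\ge1/N$ for small $\gamma$.

Take the function given by Proposition \ref{pro:mixture}, transport it to the original variables by $\Psi_0\circ\Psi$, and call the result $\varphi$. This map preserves volume and Poisson brackets. As $|\Psi-\id|\le C$, Cauchy's estimates bound its derivative by $C/\rho$ on $\T^d\times B(2\rho)$. A symplectic matrix and its inverse have the same norm, so the same bound holds for the inverse map. Together with \eqref{eq:corr}, this gives
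\[
\ip\varphi{e'\cdot p}\ge c\rho^d,\qquad\|\nabla_p\varphi\|^2\le C\rho^{d-4},\qquad\|\A\varphi\|\le e^{-cN}\le\gamma^2,
\]
where the last inequality fixes $C_3$. For small $\gamma$, Lemma \ref{lem:test} applies and yields $\gamma D_\gamma(e')\ge c\rho^{d+4}$. Finally, $\rho\ge c(\log\log(1/\gamma))^{-(d+2)}$.
\end{proof}

\subsection{Smooth potentials and exact first integrals in the plane}

Without analyticity, we use the function $W$ of Theorem \ref{thm:kam} a), which is conserved to every finite order near most invariant tori.

\begin{proposition}\label{pro:smooth}
For every $\sigma<1$, we have $D_\gamma(e')\ge c\gamma^{-\sigma}$ for all small $\gamma$ and all unit vectors $e'$ with $|e'-e|\le1/4$.
\end{proposition}

\begin{proof}
Let $\omega_*$ be a Lebesgue density point of $\Omega_\alpha$. In the coordinates $(\Theta,W)$, the smooth function $\A W$ vanishes on $\T^d\times\Omega_\alpha$. For each fixed $\Theta$, its Taylor series in $W$ at $\omega_*$ is zero. Otherwise the lowest nonzero term would prevent $\A W$ from vanishing on the tip of an open cone with vertex $\omega_*$, contrary to the choice of $\omega_*$. Hence $|\A W|\le C_j|W-\omega_*|^j$ near $W^{-1}(\omega_*)$ for every $j$.

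With $\zeta$ as in the proof of Lemma \ref{lem:well}, let $\varphi=\zeta(|W-\omega_*|^2/\rho^2)$, extended by zero outside $U$. For small $\rho$,
\[
\ip\varphi{e'\cdot p}\ge c\rho^d,\qquad\|\nabla_p\varphi\|^2\le C\rho^{d-2},\qquad\|\A\varphi\|\le C_j\rho^{j-1}.
\]
Choose $\rho=\gamma^{(1-\sigma)/(d+2)}$, and take $j$ so large that $\rho^{j-1-d}=o(\gamma)$. Lemma \ref{lem:test} then gives $\gamma D_\gamma(e')\ge c\rho^{d+2}=c\gamma^{1-\sigma}$.
\end{proof}

In the plane, the invariant tori separate each energy level. This allows us to remove the error altogether, by letting the observable vary only across these tori.

\begin{proposition}\label{pro:plane}
If $d=2$, then $D_0(e')\ge c$ for all unit vectors $e'$ with $|e'-e|\le1/4$.
\end{proposition}

\begin{proof}
With $\mathcal C$ as in \eqref{eq:cantor} and $|\cdot|$ denoting Lebesgue measure, let
\[
F(\vartheta)=\min\big\{|\mathcal C\cap(-\infty,\vartheta]|,\ |\mathcal C\cap[\vartheta,\infty)|\big\}.
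\]
This function is Lipschitz, nonnegative and not identically zero. It is constant on each component of $\R\setminus\mathcal C$, and it vanishes on the two unbounded ones. The sector
\[
\Sigma=\{\omega:\ 9/10\le|\omega|\le11/10,\ |\arg\omega-\arg e|\le1/20\}
\]
is a compact subset of $\Omega$. Every $\omega\in\Sigma$ with $\arg\omega\in\mathcal C$ belongs to $\Omega_\alpha$.

Let $\xi\ge0$ be smooth, supported in $\{E:|2E/\lambda^2-1|\le1/50\}$, and positive at $\lambda^2/2$. Since $\lambda^2\ge100\max|V|$ and $|W-p/\lambda|\le1/50$, we have $9/10<|W|<11/10$ at every point of $U$ where $\xi(H)\ne0$. Define
\[
\varphi=\xi(H)F(\arg W)\quad\text{on }U,\qquad\varphi=0\quad\text{elsewhere}.
\]
The support of $\varphi$ lies in the compact set $W^{-1}(\Sigma)\subset U$, so $\varphi$ is Lipschitz. To see that $\varphi\not\equiv0$, fix $\Theta$ and move $W$ along a radial segment of $\Sigma$ on which $F(\arg W)>0$. The energy is below $\lambda^2/2$ at the inner end and above it at the outer end, so it equals $\lambda^2/2$ somewhere in between.

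We claim that $\varphi$ is conserved. It suffices to consider an orbit that starts at a point where $\varphi>0$, and along it $\xi(H)$ is a positive constant. If $\arg W\in\mathcal C$ initially, the orbit lies on an invariant torus and $W$ is constant. Otherwise, $\arg W$ starts in a bounded component $(\vartheta_-,\vartheta_+)$ of $\R\setminus\mathcal C$. As long as $\arg W$ remains in this interval, the orbit stays in the compact set $W^{-1}(\Sigma)$. To leave, forward or backward in time, it would have to reach a point with $\arg W=\vartheta_\pm\in\mathcal C$. Such a point lies on an invariant torus that does not contain the starting point, so this cannot happen. Thus $F(\arg W)$ is constant along the orbit, as claimed.

Consequently $\varphi\in\I$. Inserting the best multiple of $\varphi$ in \eqref{eq:D0} and using \eqref{eq:corr}, we obtain
\[
D_0(e')\ge\frac{\beta\ip\varphi{e'\cdot p}^2}{\|\nabla_p\varphi\|^2}\ge c.\qedhere
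\]
\end{proof}

It remains to collect these results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{pro:limit} gives \eqref{eq:sandwich}. Propositions \ref{pro:analytic}, \ref{pro:smooth} and \ref{pro:plane} give the lower bounds in i), ii) and iii) on a spherical cap of radius $1/4$ about an arbitrary unit vector. Finitely many such caps cover the sphere, so the constants can be chosen independently of the direction. The limit in ii) follows by combining its lower bound with the upper bound in \eqref{eq:sandwich}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that the effective diffusion coefficient of Langevin dynamics in a smooth periodic potential grows with exponent one as the friction vanishes, whether or not the potential is separable. In the plane the one-dimensional law holds with a positive constant, and for analytic potentials in any dimension it fails by at most a power of $\log\log(1/\gamma)$.

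The main question we leave open is whether $D_0(e)$ can vanish when $d\ge3$. In these dimensions the resonant zones form a connected web, and the proof of Proposition \ref{pro:plane} has no analogue. It is plausible that Arnold diffusion along this web excludes all first integrals that contribute to \eqref{eq:D0}, in which case some loss in Theorem \ref{thm:main} i) would be necessary. We have not proved this, and we have not optimized the power $(d+2)(d+4)$. In the plane, it would be useful to know the rate at which $\gamma D_\gamma$ approaches its limit, since this rate determines the range of frictions over which smaller exponents are observed.

\end{document}
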